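\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\der}{\partial}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cs}{\mathsf c}
\newcommand{\sx}{\mathsf x}
\newcommand{\ha}{\mathsf a}
\newcommand{\divg}{\operatorname{div}}

\begin{document}
\title[Mach Reflection by Thin Wedges]{Mach Reflection by Thin Wedges for Potential Flow:\\ Existence up to a Sharp Distance from the Triple Point}
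\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35M10, 35R35, 35J70, 76H05, 76L05}
\keywords{Mach reflection, triple point paradox, transonic shock, free boundary, sonic circle, potential flow}

\begin{abstract}
A plane shock that hits a thin wedge undergoes Mach reflection. The description of this flow has rested on Lighthill's linearization and on computations, which show a very small irregular region at the triple point. We consider potential flow with any $\gamma>1$ and any incident shock behind which the flow is subsonic. For every small wedge angle $\theta$, we construct an exact solution consisting of the incident shock, a reflected shock, a Mach stem, and a pseudo-subsonic region between the last two. It is defined in the whole domain except for a box of size $e^{-(\kappa-o(1))/\theta}$ at the triple point, where $\kappa$ is explicit. We then prove that the size of the box is optimal: no such configuration exists outside a box of size $e^{-(\kappa+o(1))/\theta}$. This justifies the linear theory, gives the position and strength of the reflected shock, and determines the scale at which the three-shock pattern must break down. The flow inside the box is not constructed.
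\end{abstract}
\maketitle

\section{Introduction}

We study the reflection of a plane shock by a wedge of small half-angle $\theta$. For potential flow, regular reflection is by now well understood. Chen-Feldman \cite{CF1,CF2} constructed global solutions, and Bae-Chen-Feldman \cite{BCF} found their optimal regularity at the sonic circle and at the point where this circle meets the reflected shock. For thin wedges regular reflection is impossible. One observes instead a Mach reflection, in which the incident shock, the reflected shock, and the Mach stem meet away from the wedge. To our knowledge, no such configuration has been constructed for the wedge problem, and the existing rigorous constructions are local near a given triple point of the Euler equations \cite{SC1,SC2,CDY}.

One obstacle is von Neumann's triple point paradox \cite{vN}: the jump conditions for three shocks at a point may have no solution. The linear theory of Lighthill \cite{L1} seems to avoid it for small $\theta$. There the reflected wave lies on the sonic circle, and its strength vanishes at the point $T$ where this circle meets the incident shock. A reflected wave that degenerates at the junction was also proposed by Colella-Henderson \cite{CH}. On the other hand, Guderley \cite{Gu} predicted a supersonic patch at the triple point, and very small patches have been found in computations and experiments \cite{HB,TH,TSK,SA}.

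In this paper, we determine how far the three-shock pattern extends. Let $u_1$ and $c_1$ be the speed of the gas and the sound speed behind the incident shock, and let $\xi_0$ be the speed of that shock. Set $u=u_1/c_1$ and $m=(\xi_0-u_1)/c_1$, and assume that $u<1$. Let $N_\delta$ be the box at $T$ of half-length $\delta$ along the sonic circle and of width of order $\delta^2$ across it. Let $\delta_*(\theta)$ be the infimum of those $\delta$ for which the reflection problem has, outside $N_\delta$, a solution with three shocks and subsonic flow between the reflected shock and the stem (Definition \ref{def}). Theorems \ref{thmA} and \ref{thmB} together state that
\begin{equation}\label{main}
\lim_{\theta\to0}\theta\log\frac1{\delta_*(\theta)}=\kappa:=
\frac{\pi^2(1-m^2)^{3/2}(1+um)^2}{8(\gamma+1)\,u\,(2+um)\,(m+u)^2}.
\end{equation}
For example, $\kappa\approx0.18$ when $\gamma=1.4$ and the incident density ratio is $1.5$. In particular, $\delta_*(\theta)>0$, so the reflected shock cannot simply fade out at $T$. Since $\delta_*(\theta)$ is smaller than every power of $\theta$, this failure is not seen at any fixed order in $\theta$.

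The mechanism is the following. Near the sonic circle $\{x=0\}$, the main part of the equation is
\begin{equation}\label{model}
(4x+2g_x)g_{xx}-2g_x+g_{yy}=0.
\end{equation}
Up to scaling and the sign of the unknown, this is the equation analyzed in \cite{BCF}. That paper treats an expansive wave, which is $C^{1,1}$ across the circle. Here the wave is compressive, and its front is a shock of strength $O(\theta^2)$. Near $T=(0,0)$, the linear solution is $\frac23\alpha x^{3/2}y$ with $\alpha=a_0\theta$ for an explicit $a_0>0$. This function is invariant under the scaling $(x,y,g)\to(\lambda^2x,\lambda y,\lambda^4g)$ of \eqref{model}. Hence the nonlinear term has the same small effect at every scale $r=\sqrt{x+y^2}$. These effects add up according to the law
\[
r\frac{d\alpha}{dr}=-\frac2\pi\alpha^2,
\]
whose solution blows up at $\log(1/r)=\pi/(2a_0\theta)=\kappa/\theta$. We construct subsolutions and supersolutions of the full problem, with both free boundaries, that follow this law. They give the existence theorem. The subsolutions, combined with an inequality for a moment of the solution, give the nonexistence theorem.

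Several ingredients have earlier sources. The linear problem is the potential flow version of that in \cite{L1,TL}. The profile of the weak reflected shock is due to Lighthill \cite{L2}; see also \cite{HK}. The parabolic scaling at the sonic circle, and the almost tangential nature of the shock condition there, come from \cite{CF1,BCF}. The moment argument follows the idea of Sideris \cite{Si}, and \eqref{main} resembles the sharp lifespan theorems of John \cite{Jo} and H\"ormander \cite{Ho}. The regime in which the angle and the shock strength are both small has been studied asymptotically in \cite{Mo,HB,Hew}, and possible singularities at the triple point were examined in \cite{GRT}. We have not found \eqref{main} in the literature, even in a formal version.

We do not construct the flow inside $N_\delta$, where supersonic patches and further shocks are expected. Thus the existence of a Mach reflection solution of known structure in the entire domain remains open. We also do not treat the case $u\ge1$ or the full Euler equations.

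The paper is organized as follows. In Section 2, we formulate the problem and define Mach configurations. In Section 3, we solve the linearized problem and construct the comparison functions. In Section 4, we prove the existence theorem. In Section 5, we prove that the size of the box is optimal.

\section{Shock Reflection Problem and Mach Configurations}

The density and the velocity potential of a polytropic potential flow satisfy
\[
\der_t\rho+\divg(\rho\nabla\Phi)=0,\qquad
\der_t\Phi+\tfrac12|\nabla\Phi|^2+\frac{\rho^{\gamma-1}-\rho_0^{\gamma-1}}{\gamma-1}=0,\qquad\gamma>1 .
\]

\subsection{Shock Reflection Problem}
A plane shock of speed $\xi_0=\rho_1u_1/(\rho_1-\rho_0)$ separates state (0), at rest with density $\rho_0$, from state (1), with velocity $(u_1,0)$ and density $\rho_1>\rho_0$. At $t=0$ it hits the wedge $\{|x_2|<x_1\tan\theta\}$ head on. Let $c_1=\rho_1^{(\gamma-1)/2}$ and
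\[
u=\frac{u_1}{c_1},\qquad m=\frac{\xi_0-u_1}{c_1}\in(0,1),\qquad n=\sqrt{1-m^2},\qquad \mu=\frac1{m+u}.
\]
Throughout the paper we assume that $u<1$. This always holds if $\gamma\ge3$, and otherwise holds when $\rho_1/\rho_0$ is below a threshold.

We seek self-similar solutions in the form
\[
\Phi=u_1(x_1-\xi_0t)-c_1^2t\,\psi(X),\qquad X=\frac{{\bf x}/t-(u_1,0)}{c_1},
\]
and measure the density in units of $\rho_1$. With $W=X+D\psi$, the equations become
\begin{equation}\label{eq}
\divg(\rho W)=2\rho,\qquad \cs^2:=\rho^{\gamma-1}=1+(\gamma-1)\big(\psi-X\cdot D\psi-\tfrac12|D\psi|^2\big).
\end{equation}
For $C^2$ functions this is
\[
\cN[\psi]:=(\cs^2I-W\otimes W):D^2\psi=0 .
\]
It is elliptic exactly where the flow is pseudo-subsonic (subsonic, for short), that is, where $|W|<\cs$. States (0) and (1) are $\psi_0=u(X_1-m)$ and $\psi_1=0$, with densities $m\mu$ and $1$. The incident shock is $\psi_*=\max(\psi_0,\psi_1)$.

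By symmetry we work in $\Lambda=\{X_2>\max(0,(X_1+u)\tan\theta)\}$. Its boundary consists of the axis and the wedge, which meet at $O=(-u,0)$. The slip condition is
\begin{equation}\label{slip}
\der_\nu(\psi-\psi_0)=0\qquad\text{on }\der\Lambda\setminus\{O\},
\end{equation}
where $\nu$ is the outward normal.

At a point where $\psi=\psi_i$ and $D\psi\ne D\psi_i$, write $D\psi=D\psi_i-s\nu$ with $s>0$ and $|\nu|=1$. The Rankine-Hugoniot condition with state $(i)$ is
\[
\cG_i[\psi]:=j(q-s)-j(q)=0,\qquad q=(X+D\psi_i)\cdot\nu .
\]
Here $j$ is the mass flux $\rho W\cdot\nu$ as a function of $W\cdot\nu$, with $X$, $\psi$, and the tangential part of $W$ fixed. It is odd, has the sign of its argument, and satisfies $j'=\rho(1-(W\cdot\nu)^2/\cs^2)$. Two facts follow.
\begin{enumerate}
\item[(R1)] At a state with $|W\cdot\nu|<\cs$, $\cG_i$ is strictly increasing in $\der_\nu\psi$.
\item[(R2)] If $\cG_i[\psi]=0$ and $|W|\le\cs$, then $q$ exceeds the sound speed of state $(i)$, the shock is compressive, and $j(q-s')\ge j(q)$ for $0<s'\le s$.
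\end{enumerate}
Taylor expansion gives
\begin{align}
\cG_0[\psi]&=B\psi+O(\psi^2+|D\psi|^2),\qquad B:=n^2\der_1+(m+\mu)(1-X_2\der_2),\label{G0}\\
s^{-1}\cG_1[\psi]&=(X\cdot\nu)^2-1-\tfrac{\gamma+1}2s+O\big(s^2+s|X\cdot\nu-1|\big).\label{G1}
\end{align}

\subsection{Mach Configurations}
The sonic circle of state (1) is $|X|=1$, and it meets the incident shock at $T=(m,n)$. Set
\[
x=1-|X|^2,\qquad y=\arg X-\arg T,
\]
and let $N_\delta=\{|x|<\delta^2,\ |y|<\delta\}$ and $\Lambda_\delta=\overline\Lambda\setminus N_\delta$.

\begin{definition}\label{def}
A Mach configuration outside $N_\delta$ is a Lipschitz function $\psi\ge\psi_*$ on $\Lambda_\delta$ such that $\Omega:=\{\psi>\psi_*\}$ has the following properties.
\begin{enumerate}
\item[(a)] $\Omega$ is bounded and contains $O$. Its relative boundary in $\Lambda_\delta$ consists of two $C^1$ arcs: the reflected shock $\Gamma_1\subset\{X_1<m\}$, which joins $\der N_\delta$ to the axis, and the Mach stem $\Gamma_0\subset\{X_1>m\}$, which joins $\der N_\delta$ to the wedge.
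\item[(b)] $\psi\in C^2(\Omega\setminus\{O\})\cap C^1(\overline\Omega\setminus\{O\})$ satisfies \eqref{slip}, and $\cN[\psi]=0$ and $|W|<\cs$ in $\Omega\setminus\{O\}$.
\item[(c)] $D\psi\ne D\psi_i$ and $\cG_i[\psi]=0$ on $\Gamma_i$, for $i=0,1$.
\end{enumerate}
\end{definition}

Such a function is a weak solution of \eqref{eq} outside the box, with compressive shocks, and it equals the incident shock far away. The inequality $\psi\ge\psi_*$ corresponds to an admissibility condition in \cite{CF2}. The definition assumes no smallness and no closeness to the linear solution.

\section{Comparison Functions}

Positive constants $c$ and $C$ are independent of $\theta$ and of the small parameters introduced below, and $o(1)$ refers to $\theta\to0$.

\subsection{The Linearized Problem}
Let $E=X\cdot D$. The linearization of $\cN$ at state (1) is
\[
L=\Delta-E(E-1)=4x(1-x)\der_x^2-2(1+x)\der_x+(1-x)^{-1}\der_y^2 .
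\]
One has $L(x^{3/2}A)=x^{3/2}\cD A$, where
\[
\cD=\cD_0-4x^2\der_x^2-14x\der_x+\tfrac{x}{1-x}\der_y^2-6,\qquad \cD_0=4x\der_x^2+10\der_x+\der_y^2 .
\]
Let $(d,\omega)$ be polar coordinates at $O$, with angular unit vector $e_\omega$. Fix a small $\lambda_0=\lambda_0(u,\gamma)>0$. At a point $X\ne O$, let $\mathcal A$ be the class of symmetric matrices ${\bf a}$ with $|{\bf a}|\le1/\lambda_0$ and ${\bf a}e_\omega\cdot e_\omega\ge\lambda_0$. Since
\[
D^2d^\beta=\beta d^{\beta-2}\big(e_\omega\otimes e_\omega-(1-\beta)Dd\otimes Dd\big),
\]
we can fix $\beta\in(\frac12,1)$ such that, for all small $\epsilon_0>0$,
\begin{equation}\label{cusp}
{\bf a}:D^2(d^\beta+\epsilon_0d^{\beta-1}X_2)\ge c\,d^{\beta-2}\qquad\text{for all }{\bf a}\in\mathcal A .
\end{equation}
We fix $\epsilon_0$ small, depending on $u$ and $\gamma$, and set $w=d^{(\beta-1)/3}$.

\begin{lemma}\label{lin}
For some $\bar z>0$ there are continuous functions $\Psi_0,\Psi_1,\Psi_2$ on $\{x\ge0,\ X_1\le m+\bar z,\ X_2\ge0\}$, smooth where $x>0$ and $X\ne O$, with the following properties. Near the circle, $4(\gamma+1)\Psi_i=\frac23x^{3/2}A_i$, where $A_i$ is smooth across the circle and even in $X_2$. Moreover:
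\begin{enumerate}
\item[(i)] $L\Psi_0=0$; $B\Psi_0=0$ on $\{X_1=m\}$; and $-\der_2\Psi_0=u\,{\bf 1}_{\{X_1>-u\}}$ on $\{X_2=0\}$. Also $\Psi_0>0$ where $x>0$ and $X_1\le m$, and $|D^k\Psi_0|\le C_kw\,d^{1-k}$ near $O$ for $k\ge1$. Finally, $A_0(0,y)>0$ for $y>0$, and $A_0(0,y)=a_0y+O(y^2)$ with $a_0=\pi/(2\kappa)$.
\item[(ii)] $L\Psi_1\le-cx^{3/2}w^3/d$; $B\Psi_1\ge cx^{3/2}$ on $\{X_1=m\}$; $\Psi_1\ge cx^{3/2}(m-X_1+x)$ for $X_1\le m$; and $A_1(0,0)=0$. Near $O$, the function $\Psi_1+d^\beta+\epsilon_0d^{\beta-1}X_2$ is smooth. On $\{X_2=0\}$ we have $-\der_2\Psi_1\ge0$, and $-\der_2\Psi_1=\epsilon_0w^3$ if $X_1>-u$.
\item[(iii)] $\Psi_2$ is smooth at $O$ and even in $X_2$, $L\Psi_2\le0$, $A_2>0$, and $B\Psi_2\ge0$ on $\{X_1=m\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Step 1. Identify $\Psi(X)$ with the homogeneous function $t\Psi(\sx/t)$ of $(t,\sx)\in\mathbb R^3$. Then $L$ becomes $\Box=\Delta_\sx-\der_t^2$. Set
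\[
t'=\frac{t-m\sx_1}n,\quad z=\frac{mt-\sx_1}n,\quad Q=t^2-|\sx|^2=t'^2-z^2-\sx_2^2,\quad V=\mu\der_{t'}-\der_z .
\]
On $\{z=0\}$ we have $B=nV$. If $F$ is homogeneous of degree $k$, then
\begin{equation}\label{box}
\Box(Q^pF)=Q^p\Box F-2p(2p+2k+1)Q^{p-1}F .
\end{equation}
Let $P=Q^{1/2}\tilde P$ be homogeneous of degree $0$ in the forward cone, with $\tilde P$ smooth near the boundary of the cone. For a point $p$ in the cone with $z\ge0$, or with $z$ slightly negative, define
\[
\mathcal IP(p)=\int_0^{\lambda_*}P(p-\lambda V)\,d\lambda,
\]
where $\lambda_*$ is the value at which the ray leaves the cone. Along the ray $z$ increases and $VQ=2(\mu t'+z)>0$. Hence $\lambda_*$ is $Q$ times a smooth positive function. Substituting $\lambda=\lambda_*\lambda'$, we find that $\mathcal IP=\frac23Q^{3/2}\tilde\Psi$, where $\tilde\Psi$ is smooth near the boundary of the cone and equals $\tilde P/VQ$ on it. Also $V\mathcal IP=P$. By \eqref{box}, $\Box\mathcal IP$ vanishes on the boundary of the cone, so $\Box\mathcal IP=\mathcal I\Box P$.

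Step 2. Let $\Psi_0=\mathcal IP_0$, where
\[
P_0=\frac{u(2+um)}{\pi n\sqrt{1-u^2}}\Big(\operatorname{artanh}\frac{\sqrt Q}{l_-}-\operatorname{artanh}\frac{\sqrt Q}{l_+}\Big),\qquad
l_\mp=\frac{(1+um)t'\mp(m+u)z}{n\sqrt{1-u^2}} .
\]
Then $P_0=0$ for $z=0$ and $P_0>0$ for $z>0$. In the cone, $\Box\operatorname{artanh}(\sqrt Q/t)=-2\pi\delta(\sx)$. Since $l_-=(t+u\sx_1)/\sqrt{1-u^2}$, Lorentz invariance gives
\[
\Box P_0=-\tfrac{2u(2+um)}{n}\,\delta(\sx_1+ut)\,\delta(\sx_2)
\]
in the region considered. As $V(\sx_1+ut)=(2+um)/n$, it follows that $L\Psi_0=-2u\,{\bf 1}_{\{X_1>-u\}}\delta(X_2)$. Since $\Psi_0$ is even, this is the stated Neumann condition. The right side is a derivative of a bounded function, so $\Psi_0\in W^{1,p}$ near $O$ for all $p<\infty$. Scaled Schauder estimates then give the bounds on $D^k\Psi_0$. On the circle, with $t=1$,
\begin{equation}\label{A0}
A_0=\frac{4(\gamma+1)\,u\,(2+um)(m+u)\,z}{\pi(\mu t'+z)\big((1+um)^2t'^2-(m+u)^2z^2\big)} .
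\end{equation}
At $T$ we have $t'=n$, $z=0$, and $dz/dy=1$, which gives $a_0=\pi/(2\kappa)$.

Step 3. Let $P_1=Q^{1/2}t'^{-3}(8t'z+Q-4z^2)$. By \eqref{box}, for $0\le z\le t'$,
\[
\Box P_1\le-2Q^{1/2}t'^{-3},\qquad P_1\ge Q^{1/2}t'^{-3}(4t'z+Q).
\]
Let $\chi_1\ge0$ be even in $X_2$, compactly supported in the open disc, and equal to $1$ near $[-u,m+\bar z]\times\{0\}$. By \eqref{cusp}, (ii) holds for
\[
\Psi_1=K_1\mathcal IP_1-\chi_1(d^\beta+\epsilon_0d^{\beta-1}X_2)
\]
if $K_1$ is large and $\bar z$ is small. Finally, (iii) holds for $\Psi_2=Q^{3/2}t'^{-2}$.
\end{proof}

\subsection{Definition of the Comparison Functions}
Near the circle we write $g=4(\gamma+1)\psi$. For constant $A$, let
\[
\tau=\sqrt{x+A^2/4},\qquad \cP(x,A)=\tfrac23A\tau^3+\tfrac12A^2\tau^2-\tfrac1{24}A^4 .
\]
Then $\cP_x=A\tau+\frac12A^2$ and $\cP_{xx}=A/(2\tau)$, so $\cP$ solves \eqref{model}. For $A>0$ it vanishes at $\tau=A/4$, that is, at $x=-\frac3{16}A^2$, and there $4x+\cP_x=0$. Thus $\cP$ is the profile of a weak shock.

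We need a solution $\Theta$ of
\[
(1-Y^2)\Theta''-5Y\Theta'+5\Theta=6Y
\]
that is analytic on $(-1,3)$. It is obtained as a power series at the regular singular point $Y=1$, where the exponents are $0$ and $-\frac32$. The derivative of $(1-Y^2)^{5/2}(Y\Theta'-\Theta)$ is $6Y^2(1-Y^2)^{3/2}$. Integrating over $[0,1]$, we get
\begin{equation}\label{Theta}
\Theta(0)=3\pi/16 .
\end{equation}

Fix $K\ge2$. Let $\phi$ be a smooth function on $[0,\infty)$, constant for large arguments, with $0\le\phi'\le\phi^2$ and $\phi(t)=1/(1-t)$ on $[0,1-1/K]$. In Sections 3 and 4, constants may depend on $K$. We consider two cases.
\begin{itemize}
\item[] {\it Case A} (both signs): $\eps=\sin\theta$, $\sigma=0$, and $\delta=e^{-\kappa'/\theta}$ with a fixed $\kappa'\in(0,(1-1/K)\kappa)$.
\item[] {\it Case B} (lower sign only): $0<\eps\le\sin\theta$ and $0<\sigma\le\theta$.
\end{itemize}
We usually omit the superscript $\pm$. Set
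\[
\bar\psi=\eps\Psi_0\pm\eps^{3/2}\Psi_1-\eps\sigma\Psi_2,\qquad \bar A=\eps A_0\pm\eps^{3/2}A_1-\eps\sigma A_2 .
\]
The function $\bar A(0,\cdot)$ has a simple zero $y_*$ with $c\sigma\le y_*\le C\sigma$. Its slope there is $\alpha_*=a_0\eps(1+o(1))$. Let $T_*$ be the point $(x,y)=(0,y_*)$.

Fix a small $\bar y>0$, and then a much smaller $\bar x>0$ such that $\chi_1=0$ for $x\le2\bar x$. Let $\chi(y)$ be a cutoff equal to $1$ for $y\le\bar y$ and to $0$ for $y\ge2\bar y$. Set $\hat y=y-y_*$ and $r=\sqrt{x+\hat y^2}$ for $y\le2\bar y$. Extend $r$ to larger $y$ as a smooth function with values in $(0,1)$, constant near the axis, and let $Y=\hat y/r$. Define
\begin{gather*}
\alpha(r)=\alpha_*\,\phi\Big(\frac2\pi(1\pm\eps^{1/5})\,\alpha_*\log\frac1r\Big),\qquad k(r)=-r\alpha'(r),\\
J=(\alpha-\alpha_*)\hat y+k\,r\,\Theta(Y)\mp\eps^{9/4}r+H,\qquad A=\bar A+\chi J .
\end{gather*}
In Case A we take $H^+=2\eps^2\delta$ and $H^-=\eps^2\delta^5r^{-4}$, and we consider only $r\ge\delta/2$; there $\phi'=\phi^2$. In Case B we take $H=0$. Set
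\[
\fm=\eps^{9/4}+\eps^{3/2}r,\qquad b=\eps^{1/8}\fm,\qquad \fe=\eps^{1/4}\fm .
\]
Considering separately $|\log r|\le\eps^{-1/4}$ and $|\log r|>\eps^{-1/4}$, we see that
\begin{equation}\label{err}
\eps^{5/2}+\eps^2r(1+|\log r|)\le C\fe .
\end{equation}
From now on $\tau$ is formed with the function $A$. On the set
\[
\cR=\{|x|\le\bar x,\ r>0,\ Y\ge-\tfrac12,\ x\ge-\tfrac12\hat y^2,\ \tau\ge|A|/6\},
\]
define
\begin{equation}\label{g}
g=\cP(x,A)+e,\qquad e=-\tfrac14\chi\alpha^2\tau^4\mp b\,r^{1/2}\tau^{7/2}.
\end{equation}
Let $\psi^\pm=g/(4(\gamma+1))$ for $x\le\bar x/2$ and $\psi^\pm=\bar\psi$ for $x\ge\bar x$, and interpolate with a cutoff in $x$. The domain of $\psi^\pm$ is
\[
\mathcal U=\big(\cR\cup\{x\ge\bar x,\ X_1\le m+\bar z\}\big)\cap\overline\Lambda .
\]
Let $\mathcal V=\{w^3\ge1/\eps\}$, which is a small disc around $O$.

\begin{proposition}\label{bar}
For small $\theta$, the following statements hold.
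\begin{enumerate}
\item[(a)] In $\mathcal U\setminus\mathcal V$, $\psi^\pm$ is subsonic and $\pm\cN[\psi^\pm]<0$. In $\mathcal V\setminus\{O\}$, $\pm{\bf a}:D^2\psi^\pm<0$ for all ${\bf a}\in\mathcal A$. Also $\pm(\psi^\pm-\psi^\pm(O))/d\to-\infty$ as $d\to0$.
\item[(b)] $\pm\der_\nu(\psi^\pm-\psi_0)$ is positive on the wedge and nonnegative on the axis.
\item[(c)] The zero set of $\psi^\pm$ in $\{x<0\}$ is a graph $x=-\frac3{16}A^2(1+o(1))$. On it, $g_x=\frac34A^2(1+o(1))$ and $\pm\cG_1[\psi^\pm]>0$.
\item[(d)] $\pm\cG_0[\psi^\pm]>0$ at the points where $\psi^\pm=\psi_0$ (in Case B, at those with $X_1\ge m$).
\item[(e)] In Case A, let $\Omega^-$ be the closed region in $\{r\ge\delta\}$ between the curves in {\rm(c)} and {\rm(d)} for $\psi^-$. Then $\psi^-<\psi^+$ in $\Omega^-$. Also $\psi^->0$ in $\Omega^-\cap\{r\le10\delta\}$, except on the curve in {\rm(c)}.
\end{enumerate}
\end{proposition}

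\subsection{Proof of Proposition \ref{bar}}
We divide the proof into five steps.

\smallskip
Step 1. {\it The region $x\ge\bar x/2$.} In the interpolation zone, $\psi^\pm-\bar\psi=O(\eps^{13/8})$ with all derivatives. This is small compared with the margin $\eps^{3/2}$ provided by $\Psi_1$. Outside $\mathcal V$ we have $|D\psi^\pm|\le C\eps^{1/2}$, and the nonlinear terms of $\cN$ are at most
\[
C(\eps w+\eps^{3/2}w^3)^2/d\le C\eps^2w^3/d .
\]
On the other hand, $\pm L\bar\psi\le-c\eps^{3/2}w^3/d$. In $\mathcal V$ we have $\eps w\le\eps^{5/3}w^3$. Hence the term $d^\beta+\epsilon_0d^{\beta-1}X_2$ dominates the first and second derivatives of $\psi^\pm$, and \eqref{cusp} applies. This proves (a) in this region, and (d) follows here from \eqref{G0}.

On the wedge,
\[
\der_\nu(\psi^\pm-\psi_0)=u(\eps-\sin\theta)+O(\eps\theta w)\pm\eps^{3/2}(\epsilon_0+O(\theta))w^3 .
\]
If $\eps\ge\theta/2$, the last term dominates the error. If $\eps<\theta/2$, we are in Case B, and the first and last terms are both negative. Their sum is then at most $-c\theta^{1/2}\eps^{3/4}w$, which again dominates the error. On the axis, only $\Psi_1$ contributes. This proves (b).

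\smallskip
Step 2. {\it The equation in $\cR$.} We write $f\in S(h)$ if $|\der_x^i\der_y^jf|\le C_{ij}h\,r^{-2i-j}$ for all $i,j$. We write $f=O_\tau(h)$ if the same holds with $\tau$ in place of $r$. From the definitions, $k\in S(\eps^2)$, $rk'\in S(\eps^3)$, and $J\in S(\eps^2r(1+|\log r|))$. Also
\begin{equation}\label{sym}
A\in S(\eps r),\qquad A_y-\alpha,\ \ rA_x,\ \ rA_{yy}\in S(\eps r+\eps^2).
\end{equation}
We have $A\ge c\eps r$ where $Y\ge\frac14$, and $x\ge\frac34r^2$ where $|Y|\le\frac12$. Consequently,
\[
c\eps r\le\tau\le Cr,\qquad A\ge-C\eps\tau,\qquad g=O_\tau(\eps r\tau^3),\qquad e=O_\tau(\eps^{9/8}\tau^4).
\]

Write $\cN$ in the coordinates $(x,y)$. If $g=O_\tau(h)$ with $h\le C\tau^4$, then
\begin{equation}\label{Ng}
\tilde\cN[g]:=4(\gamma+1)\cN[\psi]=Lg+2g_xg_{xx}+O(h^2\tau^{-4}).
\end{equation}
Indeed, each remaining term contains a factor no larger than one of $xg_xg_{xx}$, $gg_{xx}$, $g_yg_{xy}$, $g_xg_{yy}$, $g_x^2$, $g_x^2g_{xx}$. For our $g$, the error is $O(\eps^2r^2\tau^2)$. The coefficients of $g_{xx}$, $g_{xy}$, and $g_{yy}$ are comparable with $\tau^2$, $O(\tau^3)$, and comparable with $1$, respectively. So $\psi^\pm$ is subsonic.

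We have $x=\tau^2+O(A^2)$ and
\[
\cP_A=\tfrac23\tau^3+O(|A|\tau^2),\qquad \cP_{xA}=\tau+O(|A|),\qquad \cP_{AA}=\tau^2+O(|A|\tau).
\]
Apply the chain rule, and use that $\cP$ solves \eqref{model} for constant $A$. By \eqref{sym} and \eqref{err},
\begin{equation}\label{N1}
\begin{split}
\tilde\cN[\cP(x,A)]&=\tfrac23\tau^3\cD A+A_y^2\tau^2+O\big((\eps^2r+\eps^3)\tau^2+\eps^2|A|\tau\big)\\
&=\tfrac23\tau^3\cD A+\chi\alpha^2\tau^2+O(\fe\,r^{1/2}\tau^{3/2}).
\end{split}
\end{equation}
In the second line we also used $\eps^3r\tau\le C\eps^{5/2}r^{1/2}\tau^{3/2}$.

In the variables $(r,Y)$,
\[
\cD_0=\der_r^2+5r^{-1}\der_r+r^{-2}\big((1-Y^2)\der_Y^2-5Y\der_Y\big).
\]
Thus $\cD_0(\alpha\hat y)=-6kY/r+O(\eps^3/r)$ and $\cD_0(kr\Theta)=6kY/r+O(\eps^3/r)$. Also $\cD_0r=5/r$ and $\cD_0H=0$. By Lemma \ref{lin}, $\pm\cD\bar A\le-c\eps^{3/2}$; this remains true for $x<0$, where $|x|\le C\eps^2$. Finally, $\cD(\chi J)-\chi\cD_0J=O(\fe)$. Therefore
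\begin{equation}\label{N2}
\pm\cD A\le-c\,\fm/r .
\end{equation}

It remains to add $e$. For constant $A$, the linearization of $(4x+2g_x)g_{xx}-2g_x$ at $\cP$ is $(4\tau^2+2A\tau)\der_x^2+(A/\tau-2)\der_x$. It maps $\tau^p$ to
\[
p(p-3)\tau^{p-2}+\tfrac12p(p-1)A\tau^{p-3}.
\]
We have $\der_x\tau^2=1+O(\eps^2)$ and $\der_y\tau^2=O(\eps|A|)$. Also $r^2\der_x(\chi\alpha^2)$ and $r\der_y(\chi\alpha^2)$ belong to $S(\fe)$. Hence the first term of $e$ contributes $-\chi\alpha^2\tau^2+O(\fe\,r^{1/2}\tau^{3/2})$, which cancels the second term in \eqref{N1}. The second term of $e$ contributes
\[
\mp b\,r^{1/2}\tau^{3/2}\Big(\frac74+\frac{35A}{8\tau}+o(1)\Big)+O(b\tau^3/r).
\]
Since $\fe\ll b\ll\fm$, we conclude from \eqref{N1}--\eqref{N2} that
\[
\pm\tilde\cN[g]\le-c\,\fm\tau^3/r-c\,b\,r^{1/2}\tau^{3/2}<0 .
\]
This completes the proof of (a). The same computation gives $|\tilde\cN[g]|\le C\eps\tau^2$.

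\smallskip
Step 3. {\it The reflected shock.} For $x<0$, the quantities $\tau$, $A$, and $\eps r$ are comparable, and $g_x=\cP_x(1+o(1))$. This gives the statements on the zero set and on $g_x$. On the zero set, \eqref{G1} becomes
\begin{equation}\label{G1b}
s^{-1}\cG_1=-\tfrac14\big(4x+g_x+g_y^2/g_x^2\big)+O(\tau^4).
\end{equation}
Here $\tau^4$, $g_y^2/g_x^2$, and $\cP_AA_x$ are all $O(\eps^2\tau^2)$.

At $\tau=A/4$ we have $\cP_x=12\tau^2$ and $\cP_{xx}=2$. So $\cP=-e$ implies $4x+\cP_x=-\frac12e\tau^{-2}(1+o(1))$. Adding $e_x$, we obtain
\[
4x+g_x=\mp\big(\tfrac54+o(1)\big)b\,r^{1/2}\tau^{3/2}+O(\eps^2\tau^2).
\]
Since $b(r/\tau)^{1/2}\ge c\eps^{15/8}$, the first term dominates. This proves (c).

\smallskip
Step 4. {\it The stem.} For a constant $C_1$, consider the strip
\[
|Y|\le\min\big(\tfrac12,\ C_1(\eps^{1/2}+r)\big),\qquad y\le\bar y.
\]
There \eqref{Theta} and \eqref{g} give
\begin{equation}\label{strip}
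g=\tfrac23x^{3/2}\big(\bar A+(\alpha-\alpha_*)\hat y+H\big)+\fq x^2+R_1,\qquad
\fq=\frac\pi8k-\frac{\alpha^2}4\mp\frac23\eps^{9/4},
\end{equation}
with $|R_1|+r^2|\der_xR_1|\le Cbr^4$ and $|\der_yR_1|\le C(\eps^2+b)r^3$. Since $\frac\pi8k=\frac14(1\pm\eps^{1/5})\alpha_*^2\phi'$ and $\alpha^2=\alpha_*^2\phi^2$,
\begin{equation}\label{q}
\pm\fq\ge c\,\eps^{11/5}.
\end{equation}
This is the point at which the constant $2/\pi$ is determined.

At the points in (d), $|X_1-m|\le C\eps r^4$. In Case A, this implies $-Cr^2\le\hat y\le0$. In Case B, $X_1\ge m$ implies $x>0$ and $\hat y\le0$, and then $g\ge0$ implies $\hat y\ge-C(r^2+\eps r)$. In both cases the point lies in the strip, at distance $O(r^2)$ from $T$. By \eqref{G0}, $\cG_0=B\psi^\pm+O(\eps^2r^4)$, and at this point
\[
B=(2n^2\mu+O(r))\der_x+O(1)\der_y+O(1).
\]
We apply $B$ to the terms of \eqref{strip}, up to errors $O(br^2)$.
\begin{itemize}
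\item By Lemma \ref{lin}, $\pm B\bar\psi\ge c\eps^{3/2}r^3-C\eps^2r^4$.
\item The term with $(\alpha-\alpha_*)\hat y$ is nonpositive, which is the required sign for $\psi^-$. For $\psi^+$ it is $O(\fe r^2)$, because $|\hat y|\le Cr^2$.
\item The term with $H$ has the required sign, because $\pm\der_x(x^{3/2}H^\pm)\ge0$ for $|Y|\le\frac12$.
\item The term $\fq x^2$ gives $4n^2\mu\,\fq x$.
\end{itemize}
By \eqref{q}, $\pm\cG_0\ge(c\,\fm-Cb)r^2>0$. This proves (d).

\smallskip
Step 5. {\it Ordering.} In Case A, $r$ and $\hat y=y$ are the same for both signs. We have $\alpha^+-\alpha^+_*\ge\alpha^--\alpha_*^-$, and $H^+\ge H^-$ for $r\ge\delta$. In the strip, $\hat y\ge-Cr^2$ on $\Omega^-$, so \eqref{strip}, \eqref{q}, and Lemma \ref{lin}(ii) give $g^+-g^-\ge c\,\fm r^4$.

Outside the strip, $A^+-A^-\ge c\eps^{3/2}\hat y-C\eps^2r$ and $\cP_A\ge c\tau^3$, while $|e|\le C(\eps^2+b)r\tau^3$. Hence $g^+>g^-$ if $C_1$ is large. For $x\ge\bar x/2$, we use $\Psi_1>0$.

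Now let $r\le10\delta$. In the strip, $H^-\ge c\eps^2r$ dominates the negative terms in \eqref{strip}, since $|\fq|\le C\eps^{11/5}$. Outside the strip, $\cP$ dominates $e$, except near the curve in (c), where $g_x>0$. This proves (e). \qed

\medskip
We also record that, in Case A, $A^+-A^-\in S(\eps^{6/5}r)$. Therefore
\begin{equation}\label{gap}
g^+-g^-=O_\tau(\eps^{1/5}\tau^4).
\end{equation}

\section{Existence of Mach Configurations}

\begin{theorem}[Existence Theorem]\label{thmA}
Let $\gamma>1$, $u<1$, and $0<\kappa'<\kappa$. For all sufficiently small $\theta>0$, there is a Mach configuration outside $N_\delta$ with $\delta=e^{-\kappa'/\theta}$. Its shocks are $C^2$, and it has the following properties.
\begin{enumerate}
\item[(i)] $\psi=\theta\Psi_0+O(\theta^{3/2})$ uniformly in $\Omega$, where $\Psi_0$ is extended by zero outside the unit disc. In particular, the stem is $X_1=m+\theta\Psi_0(m,X_2)/u+O(\theta^{3/2})$.
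\item[(ii)] Uniformly along the reflected shock,
\[
|X|-1=\frac{3\,\mathsf A^2}{32}(1+o(1)),\qquad \rho-1=\frac{3\,\mathsf A^2}{8(\gamma+1)}(1+o(1)),
\]
where $\mathsf A=\theta A_0(0,y)\big/\big(1-\frac\theta\kappa\log\frac1y\big)$ and $A_0$ is given by \eqref{A0}.
\end{enumerate}
\end{theorem}

We use three standard results for linear uniformly elliptic equations in two dimensions.
\begin{enumerate}
\item[(E1)] Suppose that the coefficients are $C^\ha$, and that the boundary operator ${\boldsymbol\beta}\cdot D+\beta_0$ has $C^{1,\ha}$ coefficients with $|{\boldsymbol\beta}|\ge c$. Then the local $C^{2,\ha}$ estimate holds up to a smooth boundary \cite[Theorem 7.3]{ADN}. Its constant does not depend on a lower bound for ${\boldsymbol\beta}\cdot\nu$, because in the plane every nonzero real vector satisfies the complementing condition.
\item[(E2)] For bounded coefficients and a bounded right side, the interior $C^{1,\ha}$ estimate holds for some $\ha>0$. Directional derivatives of solutions of ${\bf a}:D^2v=0$ satisfy the strong maximum principle \cite[Chapter 12]{GT}.
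\item[(E3)] In a smooth bounded domain, with coefficients as in (E1), the problem is uniquely solvable in $C^{2,\ha}$ if the zeroth-order coefficient is nonpositive, ${\boldsymbol\beta}\cdot\nu>0$, and $\beta_0>0$ \cite[Theorem 6.31]{GT}.
\end{enumerate}
We fix $\ha\in(0,\frac14)$ as in (E2).

\begin{proof}[Proof of Theorem \ref{thmA}]
We use Case A with $K$ large. Since $\kappa'$ is arbitrary, it suffices to construct a configuration outside $N_{C\delta}$. The proof has six steps.

\smallskip
Step 1. {\it A fixed domain.} Let $d_0>0$ be an auxiliary parameter, much smaller than the radius of $\mathcal V$. All estimates below are uniform in $d_0$. Define $\hat\psi=\psi^-$ for $x\le\bar x$, and
\[
\hat\psi=ud\Big(\cos\omega-\chi_2(d/d_0)\cos\big(\omega-\theta\chi_3(\omega)\big)\Big)\qquad\text{for }x\ge2\bar x,
\]
with a cutoff in $x$ in between. Here $\chi_2=0$ on $[0,2]$ and $\chi_2=1$ on $[3,\infty)$, while $\chi_3=1$ near $0$ and $\chi_3=0$ near $\pi$. Then $\hat\psi-\psi_0$ is even across the axis and across the wedge, and it is constant for $d\le2d_0$.

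Let $\cM\subset\overline\Lambda$ be the region between the curve $\hat\Gamma_1$, given by Proposition \ref{bar}(c) for $\psi^-$, and the curve $\hat\Gamma_0=\{\hat\psi=\psi_0\}$. We cut it along $r=\delta$ and round the two new corners within $\{r<2\delta\}$. Glue $\cM$ to its mirror image along $\der\Lambda$, using near $O$ the conformal coordinate that straightens the corner. The result is a smooth closed disc $\widehat\cM$. The equation and the shock conditions, written for $\psi-\psi_0$, are invariant under these reflections. All auxiliary functions are chosen even.

Fix a small $\bar d>0$. We cover $\widehat\cM$ by small overlapping cells of three kinds.
\begin{itemize}
\item For $x\le\bar x$, we use the coordinates $(x',y')$ given by $(x,y)=(x_0+\tau_0^2x',\,y_0+\tau_0y')$, where $\tau_0=\tau^-(x_0,y_0)$.
\item For $x\ge\bar x$ and $d\ge\bar d/2$, we use the original coordinates.
\item For $d\le\bar d$, we use \emph{vertex cells}. These are discs of radius comparable with $d$, together with one cell $\{d<2d_0\}$ in the conformal coordinate, all rescaled to unit size.
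\end{itemize}
Derivatives and norms of functions on $\widehat\cM$ are taken in cell coordinates. In these coordinates $\hat\Gamma_0$ and $\hat\Gamma_1$ are uniformly smooth. We extend $\tau=\tau^-$ to $x\ge\bar x$ as a smooth function comparable with $1$ and constant near the wedge, and set $\varpi=\tau^4$.

Let $\chi_4$ be a cutoff equal to $1$ near $\hat\Gamma_0\cup\hat\Gamma_1$ and supported in the boundary cells. Let $e_w$ be the direction of the wedge. Define a vector field $Z$ and a function $\zeta$ by
\[
Z=-\frac{\chi_4\varpi}{\der_x\hat\psi}\,\der_x\ \text{ near }\hat\Gamma_1,\qquad
Z=\frac{\chi_4\varpi}{\der_{e_w}(\psi_0-\hat\psi)}\,e_w\ \text{ near }\hat\Gamma_0,\qquad
\zeta=\varpi+Z\cdot D\hat\psi,
\]
with $Z=0$ elsewhere. Then $\zeta\ge0$, and $\zeta=Z\cdot D\psi_i$ on $\hat\Gamma_i$. If $v$ is small in $C^1$ of each cell, the formula
\begin{equation}\label{hod}
\psi(X+vZ)=\hat\psi(X)+v\zeta
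\end{equation}
defines a function $\psi$, and $\psi=\psi_i$ on the image of $\hat\Gamma_i$. Smooth even functions $v$ give \eqref{slip}.

By the implicit function theorem, $\psi^\pm$ correspond to functions $v^\pm$ on $\cM$. We have $v^-<v^+$, and $v^-=0$ for $x\le\bar x$. By \eqref{gap} and Lemma \ref{lin}, $v^\pm=o(1)$ in $C^3$ of each cell. The one exception is the cell at $O$, where they are $o(1)$ in $C^\ha$.

\smallskip
Step 2. {\it The equations for $v$.} For $d\le\bar d$, replace the matrix $\cs^2I-W\otimes W$ by a convex combination $\tilde{\bf a}$ of it and $I$, with weight depending smoothly on $d$ and $|W|$. We leave the matrix unchanged if $|W|\le u+2\bar d$ and $d\ge5d_0$. We take $\tilde{\bf a}=I$ if $|W|\ge u+3\bar d$ or $d\le4d_0$. Since $u<1$, for small $\bar d$ and $|\psi|$ the matrix $\tilde{\bf a}$ is uniformly elliptic and belongs to $\mathcal A$.

We multiply the equation by a positive factor. This factor is $\tau^{-2}$ outside the vertex cells and is comparable with $d^2$ in them. In the cell at $O$, it is chosen so that the operator is the Laplacian of the cell coordinate. The equation then takes the form
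\[
\cF[v]:=a^{ij}(X,v,Dv)v_{ij}+f(X,v,Dv)=0 .
\]
Let $\cG[v]=\cG(X,v,Dv)$ denote $\tau^{-4}\cG_1[\psi]$ on $\hat\Gamma_1$ and $\tau^{-2}\cG_0[\psi]$ on $\hat\Gamma_0$.

By \eqref{Ng}, \eqref{G1b}, and \eqref{G0}, there is $c_*>0$ such that the following hold for $|v|+|Dv|\le c_*$. The matrix $a^{ij}$ is uniformly elliptic. Outside the vertex cells, $a^{ij}$, $f$, and $\cG$ have uniformly bounded derivatives of all orders. In the vertex cells, $a^{ij}$, $a^{ij}_v$, $f_v$, and $f_p$ are uniformly bounded, where $p$ stands for $Dv$. The computations of Section 3 and interpolation show that $\cF[0]=o(1)$ in $C^1$ and $\cG[0]=o(1)$ in $C^2$.

A change of $\der_\nu v$ alone changes only the normal derivative of $\psi$, and in the same direction. So (R1) gives $\cG_p\cdot\nu>0$. This quantity is bounded below on $\hat\Gamma_1$, and on $\hat\Gamma_0$ outside any fixed neighborhood of $T$. On $\hat\Gamma_0$ near $T$, the linearization of $\cG$ at $0$ is $\tau^{-2}B(\varpi v)$ up to $o(1)$. This equals $2n^2\mu(v_{x'}+2v)$ at the center of a cell, up to coefficients $O(r)+o(1)$. Thus $|\cG_p|\ge c$ everywhere, and at each point either $\cG_p\cdot\nu\ge c$ or $\cG_v\ge c$.

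Now multiply $\varpi$ by a uniformly smooth function with values in $[\frac12,1]$ that equals $1$ on the boundary and has a large fixed outward derivative. This adds a large multiple of $\cG_p\cdot\nu$ to $\cG_v$. After reducing $c_*$, we therefore have
\begin{equation}\label{obl}
\cG_p\cdot\nu>0,\qquad|\cG_p|\ge c,\qquad\cG_v\ge c .
\end{equation}
By Proposition \ref{bar}, $\pm\cF[v^\pm]<0$ away from $O$, and $\pm\cG[v^\pm]>0$.

\smallskip
Step 3. {\it A fixed point.} For a given $\bar v$, define the linear operators
\begin{align*}
L_{\bar v}v&=a^{ij}(X,\bar v,D\bar v)v_{ij}+\int_0^1(f_p\cdot Dv+f_vv)\,dt,\\
B_{\bar v}v&=\int_0^1(\cG_p\cdot Dv+\cG_vv)\,dt,
\end{align*}
where the integrands are evaluated at $(X,t\bar v,tD\bar v)$. Then $\cF[v]=\cF[0]+L_vv$ and $\cG[v]=\cG[0]+B_vv$.

Let $\chi_5$ pass from $0$ to $1$ as $r$ goes from $5\delta$ to $6\delta$, and let $\chi_6$ do so as $r$ goes from $2\delta$ to $3\delta$. Both equal $1$ away from $T$. Let $\Pi\bar v=\min(v^+,\max(v^-,\bar v))$. Choose $K_2=K_2(\theta)\ge1$ such that $\der_\nu v^++K_2v^+>0$ on $\der\widehat\cM\cap\{r\le3\delta\}$. Consider the linear problem
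\begin{equation}\label{lp}
\begin{aligned}
&\cF[0]+\big(\chi_5L_{\bar v}+(1-\chi_5)L_{v^+}\big)v=\lambda(v-\chi_5\Pi\bar v)&&\text{in }\widehat\cM,\\
&\chi_6\Big(\cG[0]+\big(\chi_5B_{\bar v}+(1-\chi_5)B_{v^+}\big)v\Big)+(1-\chi_6)(\der_\nu v+K_2v)=0&&\text{on }\der\widehat\cM .
\end{aligned}
\end{equation}
Here $\lambda$ is a large constant independent of $\theta$.

Let $\mathcal K$ be the set of even functions on $\widehat\cM\setminus\{r<4\delta\}$ whose norm is at most $c_*$ in $C^{1,\ha}$ of each vertex cell and in $C^{2,\ha}$ of each other cell. It is convex and compact in $C^1$. For $\bar v\in\mathcal K$, (E3) gives a unique solution $v$ of \eqref{lp}, and $v$ is even.

The maximum principle and \eqref{obl} give $\sup|v|=o(1)$. Outside the vertex cells, $\Pi\bar v$ is uniformly Lipschitz and is $o(1)$, so it is $o(1)$ in $C^\ha$. We apply (E2) in the vertex cells, and the Schauder estimates, including (E1), in the other cells. The norms defining $\mathcal K$ are then $o(1)$ for $v$. Thus $\bar v\mapsto v$ maps $\mathcal K$ into itself. It is continuous, by compactness and uniqueness. The Schauder fixed point theorem gives a solution $v\in C^{2,\ha}(\widehat\cM)$ of \eqref{lp} with $\bar v=v$.

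\smallskip
Step 4. {\it The bounds $v^-\le v\le v^+$.} Suppose that $v-v^+$ has a positive maximum $h$ at a point $P\in\cM$. By Proposition \ref{bar}(a), $P\ne O$. By (b), $P$ is not on the wedge. This includes the foot of $\hat\Gamma_0$, where the two curves are orthogonal. If $P$ is on the axis, then (b) shows that $\der_\nu(v-v^+)=0$ at $P$.

Hence, if $P\notin\der\widehat\cM$, we have $Dv=Dv^+$ and $D^2v\le D^2v^+$ at $P$. The left side of the first equation in \eqref{lp} is
\[
\chi_5\cF[v]+(1-\chi_5)(\cF[0]+L_{v^+}v)\le\cF[v^+]+Ch<Ch .
\]
The right side is at least $\lambda h$, which is a contradiction when $\lambda>C$.

If $P\in\der\widehat\cM$, then $D(v-v^+)$ is a nonnegative multiple of the outward normal. By \eqref{obl} and the choice of $K_2$, the left side of the boundary condition is positive. This is again a contradiction.

The proof that $v\ge v^-$ is the same, since $v^-=0$ wherever $\chi_5<1$. Therefore $\Pi v=v$, and $\cF[v]=0$ and $\cG[v]=0$ outside $\{r<6\delta\}$.

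\smallskip
Step 5. {\it The vertex.} The function $\varphi=\psi-\psi_0$ satisfies $\tilde{\bf a}:D^2\varphi=0$ for $d\le\bar d$, and it is even across both walls. It is $C^1$ in the conformal coordinate at $O$, and the opening $\pi-\theta$ is less than $\pi$. Hence $D\varphi(O)=0$. On $\{d=\bar d\}$ we have $|D\varphi|=u+o(1)$.

By the maximum principle in (E2), applied also across the walls, $|D\varphi|\le u+o(1)$ for $d\le\bar d$. Since $W=X-O+D\varphi$, we get $|W|\le u+2\bar d$. Thus the equation is unmodified for $d\ge5d_0$. Letting $d_0\to0$ along a sequence, we obtain a Lipschitz subsonic solution $\psi$ of $\cN[\psi]=0$. It is $C^2$ away from $O$ and satisfies \eqref{slip} and both shock conditions. Let $\Gamma_i$ be the image of $\hat\Gamma_i$, and let $\Omega'$ be the image of $\cM\setminus\{r<7\delta\}$.

\smallskip
Step 6. {\it Positivity and conclusion.} We show that $\psi>0$ in $\Omega'\setminus\Gamma_1$. This holds near $\Gamma_1$, where $g_x>0$. It holds for $x\ge\bar x$, where $\psi\ge\psi^-\ge c\eps$. It holds on the image of $\{r=7\delta\}$, by \eqref{hod}, $v\ge0$, and Proposition \ref{bar}(e).

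By the strong maximum principle, a nonpositive minimum of $\psi$ in $\Omega'\setminus\Gamma_1$ could then occur only on $\Gamma_0$. At such a point $\der_2\psi=0$, because $\psi=u(X_1-m)$ on $\Gamma_0$. Also $\der_1\psi<0$, by the Hopf lemma. Then \eqref{G0} gives $\cG_0<0$, a contradiction.

It follows that $\psi>\psi_0$ in $\Omega'\setminus\Gamma_0$, because $\der_1(\psi-\psi_0)<0$ for $X_1\ge m$. Extending $\psi$ by $\psi_*$, we obtain a Mach configuration outside $N_{C\delta}$. Statement (i) follows from $\psi^-\le\psi\le\psi^+$. Statement (ii) follows from Proposition \ref{bar}(c), the bound $v=o(1)$ in $C^2$, the relation $\rho-1=g_x(1+o(1))/(2(\gamma+1))$ on $\Gamma_1$, and $\frac2\pi a_0=1/\kappa$.
\end{proof}

\section{Optimality of the Distance from the Triple Point}

\begin{theorem}\label{thmB}
Let $\gamma>1$, $u<1$, and $\kappa''>\kappa$. For all sufficiently small $\theta>0$, there is no Mach configuration outside $N_\delta$ with $0<\delta\le e^{-\kappa''/\theta}$.
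\end{theorem}

Suppose that $\psi$ is such a configuration. We first bound $\psi$ from below, and then show that this lower bound is incompatible with conservation of mass.

\begin{lemma}\label{geo}
The shock $\Gamma_1$ is a graph $x=f(y)<0$. The set $\Sigma=\{|X|\le1,\ X_1\le m\}\cap\Lambda_\delta$ is contained in $\Omega$. For $y$ less than a fixed small constant,
\[
\sqrt{-f(y)}\le\tfrac34y+2\delta .
\]
\end{lemma}

\begin{proof}
By (R2), $q=X\cdot\nu>1$ on $\Gamma_1$. So $\Gamma_1$ is a polar graph outside the unit circle, with $\Omega$ on its inner side. The connected set $\Sigma$ contains $O$ and meets neither shock, so it lies in $\Omega$.

Where $|x|$ is small, so is $s$, and \eqref{G1} gives $q^2-1=\frac{\gamma+1}2s+O(s^2)$. Let $q_t$ be the tangential component of $X$. The inequality $|W|\le\cs$ gives
\[
q_t^2\le\cs^2-(q-s)^2=(q^2-1)(1+O(s)).
\]
Since $|x|=q_t^2+q^2-1$, we get $q_t^2\le\frac12|x|(1+O(|x|))$. Also $|f'|=2|X|^2|q_t|/q$. Hence $|(\sqrt{-f})'|\le\frac34$ as long as $|f|$ is small. The shock starts on $\der N_\delta$, so the bound follows.
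\end{proof}

We now use Case B with $\sigma=C\delta$, where $C$ is chosen so that $y_*\ge3\delta$ for every $\eps$. Then $\cR$ does not meet $\overline{N_\delta}$. We write $\psi^-_\eps$ for $\psi^-$, and set $\psi^-_\eps(T_*)=0$.

\begin{lemma}\label{low}
For every $K\ge2$, if $\theta$ is sufficiently small, then $\psi\ge\psi^-_\eps$ in $\mathcal U$ with $\eps=\sin\theta$.
\end{lemma}

\begin{proof}
We have $\psi_\eps^-<\psi_*$ on the relative boundary of $\mathcal U$ in $\overline\Lambda$, except at $T_*$. Indeed, $g<0$ where $\tau=A/6$ or $Y=-\frac12$, and $\psi_0\ge c$ on the rest. So $C_\eps=\{\psi^-_\eps\ge\psi_*\}\cup\{T_*\}$ is compact.

As $\eps\to0$, the sets $C_\eps$ lie in shrinking neighborhoods of $\Sigma$. Since $\psi>\psi_*$ on $\Sigma$, the inequality $\psi\ge\psi^-_\eps$ holds for small $\eps$. By continuity in $\eps$, it suffices to show that $\psi\ge\psi^-_\eps$ implies $\psi>\psi^-_\eps$ on $C_\eps$. Suppose that equality holds at $P\in C_\eps$.

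{\it Case 1: $P\in\Omega$.} Then $P\ne T_*$. By Proposition \ref{bar}(a)--(b), $P$ is neither $O$ nor a point of the wedge. Moreover, $D\psi=D\psi^-_\eps$ and $D^2\psi\ge D^2\psi^-_\eps$ at $P$, even if $P$ is on the axis. With ${\bf a}=\cs^2I-W\otimes W$, we get ${\bf a}:D^2\psi^-_\eps\le0$. If $P\notin\mathcal V$, this contradicts (a).

If $P\in\mathcal V$, we check that ${\bf a}\in\mathcal A$. From $|W|<\cs$ and \eqref{eq}, both $W$ and $\cs$ are bounded at $P$, and
\[
\cs^2\ge\frac{2+(\gamma-1)u^2}{\gamma+1}-o(1).
\]
The constant on the right is greater than $u^2$. In $\mathcal V$ the gradient of $\psi^-_\eps$ is dominated by that of $\eps^{3/2}(d^\beta+\epsilon_0d^{\beta-1}X_2)$, which is radial up to a relative error $O(\epsilon_0)$. Hence $|W\cdot e_\omega|\le u+C\epsilon_0+o(1)$. So ${\bf a}\in\mathcal A$ for our small $\lambda_0$ and $\epsilon_0$, and (a) again gives a contradiction.

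{\it Case 2: $P\notin\Omega$.} Then $\psi^-_\eps(P)=\psi_*(P)$ and $P\notin\Sigma$. So $P$ lies on the curve in Proposition \ref{bar}(c) or on that in (d). It is a limit of points where $\psi\ge\psi^-_\eps>\psi_*$, so $P\in\Gamma_i$ for $i=1$ or $0$, respectively. It is not the foot of $\Gamma_0$, by (b), since \eqref{slip} makes $\Gamma_0$ orthogonal to the wedge.

The two curves are tangent at $P$; on the axis this follows from \eqref{slip}. Thus $D\psi^-_\eps=D\psi_i-s'\nu$ with $0<s'\le s$. By (R2), $\cG_i[\psi^-_\eps]\ge0$, which contradicts (c) or (d).
\end{proof}

Fix $\eps=\sin\theta$. Let $T_*^\perp$ be the unit tangent to the circle at $T_*$ in the direction of increasing $y$. For a constant $K_3$ chosen below, introduce the coordinates
\[
t=1-X\cdot T_*,\qquad\eta=X\cdot T_*^\perp-K_3t,\qquad\hat t=|t|+\delta^2 .
\]
We work in a small rectangle $\{-C_2\delta^2\le t\le\bar t,\ 0\le\eta\le\bar\eta\}$. It lies in $\{X_1<m\}$ and does not meet $N_\delta$.

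We have $-x\ge(X\cdot T_*^\perp)^2-2t$. So Lemma \ref{geo} gives $(X\cdot T_*^\perp)^2\le6t+C\delta^2$ on the part of $\Omega$ in the rectangle. If $C_2$ is large and $\bar t$ is small, then $\psi$ vanishes near the sides $t=-C_2\delta^2$ and $\eta=\bar\eta$, and $\eta\le C\hat t^{1/2}$ on its support. The inequality $|W|\le\cs$ gives $|D\psi|\le C(1+\psi^{1/2})$. Hence $\psi\le C\hat t$ and $|D\psi|\le C$. Define
\[
G(t)=\int_0^{\bar\eta}\eta\,\psi\,d\eta,\qquad M(t)=t^{-3}G(t).
\]

\begin{lemma}\label{ric}
There are constants $c,C,\bar t>0$, depending only on $u$ and $\gamma$, such that
\[
tM'\le-cM^2+Ct^{1/2}\qquad\text{for a.e. }t\in[\delta^2,\bar t\,].
\]
\end{lemma}

\begin{proof}
Step 1. Let $\ell=\psi-X\cdot D\psi$, and set
\[
R=\rho W-X-(\ell X+D\psi),\qquad R_0=\rho-1-\ell .
\]
Conservation of mass, including the jump condition on $\Gamma_1$, becomes
\begin{equation}\label{div}
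L\psi=-\divg R+2R_0
\end{equation}
in the sense of distributions. Both $R$ and $R_0$ are smooth functions of $(X,\psi,p)$, where $p=D\psi$, and they are $O(|p|^2+\psi^2)$.

For $X=T_*$ and $\psi=0$, we have $R\cdot T_*=\rho W\cdot T_*-1$. This is negative for $p\ne0$, because $\rho|W|$ attains its maximum $1$ only at the sonic speed. Its quadratic part is $-\frac{\gamma+1}2(p\cdot T_*)^2-\frac12(p\cdot T_*^\perp)^2$. By compactness, in a sufficiently small rectangle,
\[
R\cdot T_*\le-c|D\psi|^2+C\psi^2 .
\]
Choose $K_3$ so large that $R\cdot(K_3T_*+T_*^\perp)+2\eta R_0\le-|D\psi|^2+C\psi^2$.

Step 2. Test \eqref{div} with $\eta_+{\bf 1}_{\{t<t_0\}}$, which is legitimate for a.e.\ $t_0$. Let $I$ be the integral of $|D\psi|^2$ over $\{t<t_0,\ \eta>0\}$. Below, $\hat t$ and $G$ are evaluated at $t_0$, and we then write $t$ for $t_0$. Integration in $t$ gives $\int\psi^2d\eta\le C\hat t\,I$ on every line $t\le t_0$. So the right side of the tested equation is at most
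\[
-c\int_{\{t=t_0\}}\eta|D\psi|^2d\eta-\tfrac12I\le-c\,\frac{G'^2}{\hat t}-\tfrac12I,
\]
where we used the Cauchy-Schwarz inequality and $\eta\le C\hat t^{1/2}$.

For the left side, let $\tilde E=t\der_t+\eta\der_\eta$. Then
\[
L=\der_\eta^2+2\tilde E(\der_t-K_3\der_\eta)-\tilde E(\tilde E-1).
\]
With $G_0=\int\psi\,d\eta$, the left side equals
\[
\int\psi(\cdot,0)+(2t-t^2)G'-6(1-t)G-12\int G+2K_3\Big(tG_0-3\int G_0\Big),
\]
where the integrals are taken in $t$ from $-C_2\delta^2$. The first term is nonnegative. We have $G+G_0\le C\hat t^{3/4}I^{1/2}$, at $t_0$ and at all smaller $t$. So $tG$, $\int G$, $tG_0$, and $\int G_0$ can be absorbed into $\frac12I$, at the cost of $C\hat t^{7/2}$. Similarly, $t^2G'$ can be absorbed into $G'^2/\hat t$. We obtain
\begin{equation}\label{ode}
2tG'-6G+c\,\frac{G'^2}{\hat t}\le C\hat t^{7/2}.
\end{equation}

Step 3. Inequality \eqref{ode} implies $|G'|\le C(\hat t^2+\sqrt{\hat tG})$. Since $G(-C_2\delta^2)=0$, it follows that $G\le C\hat t^3$. Thus $0\le M\le C$ for $t\ge\delta^2$, and there \eqref{ode} reads
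\[
2tM'+c\,(3M+tM')^2\le Ct^{1/2}.
\]
If $tM'\ge-M$, this is the claimed inequality. Otherwise, $tM'<-M\le-M^2/C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Fix $K$, and let $r_1=e^{-\kappa/\theta}$ and $t_1=r_1^2/4$. For small $\theta$ and $r\le r_1$, the argument of $\phi$ exceeds $1-1/K$, so $\alpha(r)\ge\frac12Ka_0\theta$. Where $\frac14\le Y\le\frac34$ and $r\le r_1$, we have $g=\frac23x^{3/2}\alpha\hat y\,(1+o(1))$. Lemma \ref{low} therefore gives
\[
M(t_1)\ge cK\theta,
\]
with $c$ independent of $K$.

Since $t_1^{1/2}\ll\theta^2$, Lemma \ref{ric} shows that $M$ increases as $t$ decreases from $t_1$ to $\delta^2$, and that $tM'\le-\frac c2M^2$ on this interval. Integrating, we get
\[
\frac c2\log\frac{t_1}{\delta^2}\le\frac1{M(t_1)}\le\frac C{K\theta}.
\]
Hence $\theta\log(1/\delta)\le\kappa+C/K+o(1)$, with $C$ independent of $K$. For large $K$, this contradicts $\delta\le e^{-\kappa''/\theta}$.
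\end{proof}

\begin{remark}
Theorems \ref{thmA} and \ref{thmB} prove \eqref{main}. Theorem \ref{thmB} assumes nothing about the flow inside the box. Thus, if a solution in the entire domain is a Mach configuration outside $N_\delta$, then $\delta\ge e^{-(\kappa+o(1))/\theta}$, whatever its structure inside. In particular, for small $\theta$, no solution is a Mach configuration outside $N_\delta$ for every $\delta>0$. This excludes the pattern suggested by the linear theory, in which three shocks meet at $T$ and the flow behind them is subsonic.
\end{remark}

\end{document}
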